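# The Néel Boundary of the SU(N) Heisenberg Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The square-lattice SU($N$) Heisenberg antiferromagnet with a single-row representation of $n$ boxes is studied by rigorous methods. Its Néel boundary is proved to lie at $N=(5.086\ldots+o(1))\,n$ as $n\to\infty$, with the thermodynamic limit taken first. On the ordered side, the magnetization is determined asymptotically, uniformly in $N$. On the other side, the model has a spin gap independent of the system size, and spin correlations decay exponentially. No saddle point or $1/N$ expansion is assumed.

---

Quantum fluctuations can destroy magnetic order even without frustration, and the SU($N$) antiferromagnet is a standard model of this effect. For single-row representations with $n$ boxes, Arovas and Auerbach [1] and Read and Sachdev [2] predicted from a uniform large-$N$ saddle point that Néel order ends at a definite ratio $n/N$. This calculation leaves two questions open. One is whether a nonuniform saddle point has lower energy, which has been examined numerically on finite clusters [3]. The other is whether the prediction survives when the volume tends to infinity at finite $N$.

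The evidence at finite $N$ comes from quantum Monte Carlo simulations. For $n=1$, the order disappears between $N=4$ and $5$ [4], at $4.57(5)$ when $N$ is made continuous [5]. Kawashima and Tanabe [6] estimated the boundary as $N^*\sim9.5$, $14$ and $20$ for $n=2,3,4$, and left open whether the phase beyond it has a gap. Larger simulations [7] confirmed the boundaries for $n=2,3$ and detected valence-bond-solid (VBS) order for $n=2$.

Proofs are known along the edges of the phase diagram. For $N=2$, infrared bounds [8] give Néel order for $n\ge2$ [9,10], and the case $n=1$ was settled recently [11]. For $n=1$ and sufficiently large $N$, spin correlations decay exponentially [12]. Large-$N$ theory has also been justified for classical vector models [13]. To our knowledge, neither phase of the present model has been established with $n$ proportional to $N$.

We work on an $L\times L$ torus with $L\ge4$ even. Put $V=L^2$, and let $\sigma_x=\pm1$ on even and odd sites. Each site carries bosons $a_{x\alpha}$, $\alpha=1,\dots,N$, with $n_x\equiv\sum_\alpha n_{x\alpha}=n$. Let $T_x^{\alpha\beta}$ be $a^\dagger_{x\alpha}a_{x\beta}$ on even sites and $a^\dagger_{x\beta}a_{x\alpha}$ on odd sites. The generators are $S_x=\sigma_x(T_x-n/N)$. Up to a constant, the Hamiltonian $N^{-1}\sum_{(xy)}\sum_{\alpha\beta}S_x^{\alpha\beta}S_y^{\beta\alpha}$ equals

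$$H=-\frac1N\sum_bA_b^\dagger A_b,\qquad A_{(xy)}=\sum_\alpha a_{x\alpha}a_{y\alpha},\tag{1}$$

where $b$ runs over nearest-neighbor bonds. Let $E_0$ be its lowest eigenvalue. In the zero-temperature Gibbs state, define

$$G(x)=\langle\operatorname{tr}T_0T_x\rangle-\frac{n^2}N,\qquad m_L^2=\frac{N}{(N-1)n^2V}\sum_xG(x).$$

Thus $G$ is the staggered spin correlation, and $m_L\ge0$ is the staggered magnetization in units of its classical value. With $\gamma=(\cos k_1+\cos k_2)/2$, and with $\int$ denoting the Brillouin-zone average, the threshold predicted in [1,2] is

$$\kappa_c=\frac12\int\frac1{\sqrt{1-\gamma^2}}-\frac12=0.19660\ldots,\qquad \kappa_c^{-1}=5.086\ldots$$

The often quoted slope $5.3$ corresponds to the two-digit value $0.19$.

We prove the following two statements.

**(i)** *The magnetization satisfies*

$$\lim_{n\to\infty}\ \sup_{N\ge2}\ \limsup_{L\to\infty}\ \Big|m_L-\max\{1-\kappa_cN/n,\,0\}\Big|=0 .$$

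**(ii)** *For every $\epsilon>0$ there are $c,C>0$ with the following property. If $N,L\ge C$ and $1\le n\le(\kappa_c-\epsilon)N$, then every non-singlet multiplet has energy at least $E_0+c$, and $|G(x)|\le N^Ce^{-c|x|}$.*

In particular, for each $\epsilon>0$ and all large $n$, there is Néel order for every $2\le N\le(\kappa_c^{-1}-\epsilon)n$ and a spin gap for every $N\ge(\kappa_c^{-1}+\epsilon)n$.

We begin by showing that the uniform saddle point gives the correct energy and correlations at fixed distances. We then pass to arbitrarily large distances, first for (ii) and then for (i). Throughout, Eq. (1) is also used in sectors with other occupations $n_x$. On a bond with occupations $p,p'$, the eigenvalues of $A_b^\dagger A_b$ are $j(N+p+p'-j-1)$ with $0\le j\le\min(p,p')$, and $[A_b,A_b^\dagger]=N+p+p'$.

Our first tool is a ground-state form of the chessboard estimate [10,14]. Give each site a *type*, consisting of a finite-dimensional real Hilbert space, a symmetric matrix $h$, and real matrices $C^i_d$ for each of the four directions $d$. Assume that transposition acts by the same permutation of the indices $i$ for all types and directions. Then

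$$\sum_xh_x-\sum_{b=(x,x+d)}\sum_iC^i_{x,d}\,C^i_{x+d,-d}\ \ge\ \sum_x\varepsilon_x .\tag{2}$$

Here $\varepsilon_x$ is the ground-state energy per site when the type of $x$ is spread over the torus by reflections in the lines bisecting bonds.

To see this, cut the torus into halves and write a real ground state in Schmidt form, $\sum s_ju_j\otimes v_j$. Use $\sum s_ju_j\otimes u_j$ and $\sum s_jv_j\otimes v_j$ as trial states for the two reflected systems. A term crossing the cut has expectation $-\sum s_js_kC_{jk}C'_{jk}$, and $2C_{jk}C'_{jk}\le C_{jk}^2+C_{jk}'^2$. The original energy is therefore at least the mean of the two reflected energies.

Now minimize the ground-state energy minus $\sum\varepsilon_x$ over all arrangements of the given types and their mirror images. Both reflections of a minimizer are minimizers. Repeated doubling, first horizontal and then vertical, produces a minimizer generated by one type. For this arrangement the difference is zero, which proves Eq. (2).

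Let $e(p)$ be the ground-state energy per site of Eq. (1) when all occupations equal $p$. Taking $C^{\alpha\beta}_d=a_\alpha^\dagger a_\beta/\sqrt N$ gives

$$H\ge\sum_xe(n_x).\tag{3}$$

This controls the hole energy $\mu(p)=e(p-1)-e(p)$. Fix a bond $b$ and put $B_{b'}=[A_{b'},A_b^\dagger]$. Since $[A_b,B_{b'}]=|b\cap b'|A_{b'}$,

$$-N[A_b,[H,A_b^\dagger]]=\sum_{b'}\big(B_{b'}^\dagger B_{b'}+|b\cap b'|A_{b'}^\dagger A_{b'}\big)\ge B_b^2 .$$

Take the expectation in the zero-temperature state at occupation $p$, and write $u=\langle A_b^\dagger A_b\rangle=-Ne(p)/2$ and $w=N+2p$. By Eq. (3), the expectation of the double commutator is at least $2u\mu(p)-2(u+w)\mu(p+1)$. Hence

$$(u+w)\,\mu(p+1)\ge u\,\mu(p)+w/2 .\tag{4}$$

At $p=0$ the terms containing $u$ are absent. Induction gives $\mu(p)\ge1/2$ for all $p\ge1$, and so $u\ge Np/4$.

We next determine the local large-$N$ limit. Given $\kappa>0$, put $\rho=\max\{\kappa-\kappa_c,0\}$ and define $t\in(0,1]$, $q$ and $\Gamma^*$ by

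$$\omega=\sqrt{1-t^2\gamma^2},\qquad\kappa+\frac12=\rho+\int\frac1{2\omega},\qquad q=\rho+\int\frac{t\gamma^2}{2\omega},$$

$$\Gamma^*_{xy}=\rho+\int e^{ik\cdot(x-y)}\frac{1+t\gamma}{2\omega}.$$

We have $t<1$ exactly when $\kappa<\kappa_c$. In that range, differentiation with respect to $t$ gives $dq/d\kappa=1/t$. In all cases,

$$\kappa+\tfrac12-tq=\tfrac12\textstyle\int\omega .\tag{5}$$

We claim that along any sequence with $N,L\to\infty$ and $n/N\to\kappa\in(0,\infty)$,

$$e(n)/N\to-2q^2.\tag{6}$$

We also claim that any translation-invariant states with $\langle H\rangle/(NV)\to-2q^2$ satisfy

$$\big\langle(A_b^\dagger A_b/N^2-q^2)^2\big\rangle\to0,\qquad N^{-2}\langle\operatorname{tr}T_0T_x\rangle\to(\Gamma^*_{0x})^2\quad(x\ne0).\tag{7}$$

For the upper bound in Eq. (6), fix $0<t'<t$. Take the one-flavor ground state of $\sum n_x-(t'/4)\sum_b(a_xa_y+\mathrm{h.c.})$ and displace each $a_x$ by $\sqrt\rho$. Its density tends to a number below $\kappa$. Its bond amplitude $\langle a_xa_y\rangle$ tends to a number $q'$, which approaches $q$ as $t'\to t$.

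The product of $N$ copies has energy at most $-2NV(q'^2+o(1))$. By Eq. (3), this energy is at least $V\langle e(n_0)\rangle$. Here $n_0$ is a sum of $N$ independent variables with bounded moments, so $\operatorname{Prob}(n_0>n)\to0$. Since $e$ is decreasing and $0\le-e(p)\le2p(p+N)/N$, we get $\langle e(n_0)\rangle\ge e(n)-o(N)$. The upper bound follows.

For the lower bound, let $\psi_x=a_x$ on even sites and $\psi_x=a_x^\dagger$ on odd sites, and set

$$\hat\Gamma_{xy}=\frac1{2N}\sum_\alpha(\psi^\dagger_{x\alpha}\psi_{y\alpha}+\psi_{y\alpha}\psi^\dagger_{x\alpha}).$$

On sectors with occupations $n+O(1)$, these operators are uniformly bounded and their commutators are $O(1/N)$. Given translation-invariant states, pass to a subsequence along which all polynomials in $\hat\Gamma$ have convergent expectations. The limit is a positive functional on a commutative algebra with bounded generators. It is therefore the expectation $\mathbb E$ for a random Hermitian matrix $\Gamma$ on $\mathbb Z^2$ with bounded entries.

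The law of $\Gamma$ is translation invariant, provided odd translations are accompanied by complex conjugation. The occupation constraint, and the positivity of $O^\dagger O$ and $OO^\dagger$ for $O=\sum f_x\psi_{x\alpha}$, give almost surely

$$\Gamma_{xx}=\kappa+\tfrac12,\qquad\Gamma\pm\sigma/2\ge0,\tag{8}$$

where $\sigma=\operatorname{diag}(\sigma_x)$. The second condition is the uncertainty relation, which is sufficient for a covariance matrix to belong to a Gaussian state [15]. In every finite box, $\Gamma$ is thus the covariance of a state of one flavor.

Regard an $\ell\times\ell$ box, with $\ell$ even, as a torus. Put $Q_b=|\Gamma_b|$ and $r_x=(\frac14\sum_{b\ni x}Q_b^2)^{1/2}$, and consider the one-flavor Hamiltonian

$$\sum_x\frac{4r_x}t\,n_x-\sum_bQ_b(a_xa_y+\mathrm{h.c.}).$$

Decompose the Gaussian state into pure states and replace their coefficients in the occupation basis by absolute values. This shows that the infimum of the energy is at most $\sum_x(4\kappa r_x/t-4r_x^2)$.

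We bound the same infimum below by Eq. (2), imposing an occupation cutoff and then removing it. A site with horizontal couplings $Q_1,Q_2$ and vertical couplings $Q_3,Q_4$ generates a pattern of period two. A Bogoliubov transformation gives, uniformly as $\ell\to\infty$,

$$\varepsilon\to\frac{2r}t\Big(\overline{\sqrt{1-t^2\xi^2}}-1\Big),\qquad\xi=\frac{\pm|Q_1+Q_2e^{i\phi}|\pm|Q_3+Q_4e^{i\phi'}|}{4r}.\tag{9}$$

The bar averages over independent signs and uniform angles. We have $|\xi|\le1$, and $\varepsilon=0$ if $r=0$.

Every even moment of $\xi$ is largest for equal couplings. Indeed, the moments of $Q_1^2+Q_2^2+2Q_1Q_2\cos\phi$ are nondecreasing in $Q_1Q_2$ at fixed $Q_1^2+Q_2^2$. We may therefore equalize $Q_1,Q_2$, and likewise $Q_3,Q_4$. After this, $4r\xi$ is distributed as $2|Q_1+Q_3e^{i\phi}|\cos\phi'$, and the same argument equalizes $Q_1,Q_3$. Each nontrivial step strictly increases the fourth moment.

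All nonconstant Taylor coefficients of $\sqrt{1-y}$ are negative. By Eq. (5), the limit in Eq. (9) is therefore $4\kappa r/t-4qr+\delta$, where $\delta\ge0$ vanishes only for equal couplings. Compare the two energy bounds, take expectations and let $\ell\to\infty$. This gives $\mathbb E[4r^2-4qr+\delta]\le0$, or

$$-2\,\mathbb Er^2\ \ge\ -2q^2+\mathbb E\big[2(r-q)^2+\delta\big].$$

The left side is $\lim\langle H\rangle/(NV)$, so Eq. (6) is proved. If this limit equals $-2q^2$, then $|\Gamma_b|=q$ almost surely on every bond. That is the first part of Eq. (7).

For the second part we must control the phases, which we do by a diamagnetic comparison. In a box with free boundaries, let $K_{xy}=\Gamma_{xy}/(4q)$ on bonds and $K_{xy}=0$ elsewhere. The Hamiltonian $\sum n_x-t\sum_{x,y}K_{yx}\psi_x^\dagger\psi_y$ has expectation $\ell^2(\kappa-tq)+O(\ell)$ in the Gaussian state. Its lowest energy is $\frac12\operatorname{Tr}(\sqrt{1-t^2K^2}-1)$.

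Expansion in closed walks gives $\operatorname{Tr}K^{2j}\le\ell^2\int\gamma^{2j}$. For $j=2$, the deficit is at least $\frac1{32}\sum_\square(1-\cos\Phi_\square)$, where $\Phi_\square$ is the flux through a plaquette. By Eq. (5), this sum is $O(\ell)$. Translation invariance then forces every flux to vanish almost surely.

Conjugate $\Gamma$ by diagonal phases so that $\Gamma_b=q$ on all bonds. The resulting matrix is unique, it obeys Eq. (8), and $\mathbb E\operatorname{Re}\Gamma$ is translation invariant. Let $K_0$ be convolution with symbol $\gamma$, and let $g_x$ be column $x$ of $\sqrt{1-tK_0}$. The binomial series shows that $g_x$ is absolutely summable, even at $t=1$. By Eq. (5),

$$\mathbb E\,\big(g_x,(\Gamma-\sigma_x\sigma/2)g_x\big)=\kappa+\tfrac12-tq-\tfrac12\textstyle\int\omega=0 .$$

Positivity gives $\Gamma g_x=\sigma_x\sigma g_x/2$. Fourier transformation shows that $\Gamma^*$ satisfies the same equation, so $(\Gamma-\Gamma^*)(1-tK_0)=0$. For $t<1$ this implies $\Gamma=\Gamma^*$. For $t=1$, each row of the difference is a bounded harmonic function on $\mathbb Z^2$. It is therefore constant, and its diagonal entry is zero, so again $\Gamma=\Gamma^*$. Since $N^{-2}\langle\operatorname{tr}T_0T_x\rangle\to\mathbb E|\Gamma_{0x}|^2$ for $x\ne0$, Eq. (7) follows.

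We now prove (ii). Local convergence alone would still allow a small nonzero magnetization at every finite $N$. To exclude it, we show that long world lines are exponentially costly.

If (ii) failed, there would be a sequence with $N,L\to\infty$ and $n/N\to\kappa\in[0,\kappa_c)$ whose $j$th member violates it with $c=1/j$ and $C=j$. It therefore suffices to prove the bounds, with fixed constants, for all late members of any such sequence. Constants below may depend on the sequence, but not on the member.

The first step is to find $\bar q,\lambda,\eta>0$ with $4\bar q<\lambda$ such that

$$H-E_0\ge\lambda\sum_x(n-n_x)+\eta N\sum_{b\in\mathcal B}F_b,\qquad F_b=\frac12\Big(\frac{A_bA_b^\dagger}{N^2\bar q^2}-1\Big).\tag{10}$$

This is to hold for every set $\mathcal B$ of disjoint bonds, in all sectors with $n-\sqrt N\le n_x\le n$. If $\kappa=0$, take $\lambda=1/2$, $\bar q=1/10$ and $\eta=1$. Then $F_b\le0$ eventually, and Eq. (10) follows from Eq. (3) and $\mu\ge1/2$.

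If $\kappa>0$, Eq. (4) gives $\mu(p+1)\ge(1-C/N)\mu(p)$ for $p\ge n/2$. For small $\delta>0$ and $n-\sqrt N\le p\le n$, it follows that $\mu(p)$ is at least $1-C\delta$ times the mean of its $\lfloor\delta N\rfloor$ preceding values. That mean telescopes. Using Eq. (6) and then letting $\delta\to0$, we obtain, uniformly for such $p$,

$$\liminf\mu(p)\ge\frac{d(2q^2)}{d\kappa}=\frac{4q}t .$$

Because $t<1$, we can choose $q<q_1<\bar q$ and $4\bar q<\lambda<4q/t$.

Let $e_\zeta(p)$ be the energy per site when the couplings on a columnar dimer covering are multiplied by $1+\zeta$. There is a $\zeta>0$ such that eventually, for all these $p$,

$$e_\zeta(p)\ge e(p)-\zeta Nq_1^2/2 .$$

Otherwise there would be a subsequence with $\zeta\to0$ whose perturbed ground states have mean $A_b^\dagger A_b/N^2$ above $q_1^2$ on the strengthened bonds. Their translation averages would have $\langle H\rangle/(NV)\to-2q^2$ and would contradict Eq. (7).

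Applying Eq. (2) with the bonds of $\mathcal B$ strengthened now gives

$$H-E_0\ge\lambda\sum_x(n-n_x)+\frac\zeta N\sum_{b\in\mathcal B}(A_b^\dagger A_b-N^2q_1^2).$$

Since $[A_b,A_b^\dagger]=O(N)$, Eq. (10) follows with $\eta=2\zeta\bar q^2$.

The second step uses the loop representation [16,17]. Represent each spin by $n$ slots, each a copy of $\mathbb C^N$. Then $A_{(xy)}^\dagger A_{(xy)}$ is the restriction to symmetric tensors of $\sum_{i,j}\sum_{\alpha\beta}|\alpha\alpha\rangle\langle\beta\beta|_{xi,yj}$. Let $\Psi$ be a normalized symmetric vector with nonnegative coefficients, and expand $\langle\Psi,e^{-\beta H}\Psi\rangle$ in its Dyson series.

A configuration consists of *links* between slots at neighboring sites, each with weight $d\tau/N$. A *strand* runs along a slot in imaginary time. On meeting a link, it crosses to the other slot and reverses its time direction. Each link thus has an upper side and a lower side. Every strand carries one of $N$ colors, and the colors at times $0$ and $\beta$ are weighted by $\Psi$. All weights are nonnegative.

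A *step* follows a strand until it has crossed a link or has run for unit time, whichever comes first. A *checkpoint* is a point where a strand is at an integer time or arrives at a link. A *trail* starts at a checkpoint, crosses the link there if there is one, and then makes $M$ steps without retracing itself. We shall choose $M$ of order $\log N$. Distances are measured in the maximum norm of space-time.

Consider trails that lie in $1\le\tau\le\beta-1$ and have mutual distances greater than $3$. Fix their sites, times and colors. Sum over the slots they occupy and over the rest of the configuration. No further link can touch an occupied slot, so the free slots evolve with $H$ between the events of the trails. Since $\Psi$ is symmetric and all slot labels are summed, the free slots may be symmetrized at every time. They then form a boson state in which $n_x$ is the number of free slots, and $n-n_x\le M+1\le\sqrt N$.

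Read upward in time, taking one of $p$ free slots with color $\alpha$ acts as $\sqrt p\,a_{x\alpha}$. Returning a slot, so that $p$ are free afterwards, acts as $a_{x\alpha}^\dagger/\sqrt p$. The square roots cancel because each occupation begins and ends at $n$. The sum is therefore a matrix element of the time-ordered evolution with the following insertions:

- Each end of a trail inserts $a_{x\alpha}$ or $a^\dagger_{x\alpha}$.
- A link used on one side inserts $A_b\,d\tau/N$ or $A_b^\dagger\,d\tau/N$, after the color of its other side is summed.
- A link used on both sides contributes only $d\tau/N$.

Put $s=1/(\eta N)$. Call a link *isolated* if it is used on one side only and no other link or end of its trail lies within time $s$ of it. We claim that the matrix element, summed over colors, is at most

$$e^{-\beta E_0}\prod_{\rm trails}\Big[N^2e^{-\lambda\mathcal T}\prod_{\rm links}w\,d\tau\Big].\tag{11}$$

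Here $\mathcal T$ is the total running time of the trail. The factor $w$ is $\bar qe^{Cs}$ for an isolated link, $1/N$ for a link used on both sides, and $C\bar q$ otherwise.

To prove this, let $\Psi(\tau)$ be the vector evolved with $H-E_0$ and the insertions. During the time $s$ before each isolated link on a bond $b$, let $\chi_b(\tau)$ rise linearly from $0$ to $1$. Reset it to $0$ at the link. Put $W=\sum_b\chi_bF_b$ and $v=e^W\Psi(\tau)$, and let $\mathcal B(\tau)$ be the set of bonds on which $\chi_b$ is rising.

By isolation and separation, no term of $H$ touches two bonds of $\mathcal B(\tau)$, and no other insertion touches such a bond. We also have $\|F_b\|\le C$ and $\|[H,F_b]\|\le C$, the latter because commutators of the $\hat\Gamma$ are $O(1/N)$. Hence $\|e^WHe^{-W}-H\|\le C|\mathcal B(\tau)|$. Since $dW/d\tau=\eta N\sum_{\mathcal B(\tau)}F_b$, Eq. (10) gives, between insertions,

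$$\frac d{d\tau}\log\|v\|\le-\lambda\sum_x(n-n_x)+C|\mathcal B(\tau)| .$$

At an isolated link, $v$ is multiplied by $A_be^{-F_b}/N$ or $A_b^\dagger e^{-F_b}/N$. Both have norm at most $\bar q$, because $y\le e^{y-1}$ and $A_b^\dagger A_b\le A_bA_b^\dagger$. The other singly used links have norm at most $C\bar q$. The two ends and the color sum cost at most $nN\le N^2$ per trail. This proves Eq. (11).

We sum Eq. (11) over the successive steps of a trail. A step without a link costs $e^{-\lambda}$. A step ending at a new link after time $\tau$ is charged $\bar qe^{Cs}e^{-\lambda\tau}d\tau$ for each of four bonds. Three corrections are needed:

- A new link within time $s$ of an earlier one is not isolated, and it destroys the isolation of at most two others. This costs a constant factor on a set of times of measure $O(Ms)$.
- A step may end on the unused side of one of at most $M+1$ earlier links. Each choice costs at most $1/(N\bar q)$.
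- The two ends destroy the isolation of at most four links, which costs one overall constant.

Whatever the earlier steps were, the total for the next step is at most

$$e^{-\lambda}+\frac{4\bar q}\lambda(1-e^{-\lambda})+O(M/N)\le\theta<1 .\tag{12}$$

Here $\theta$ is any fixed number between the sum of the first two terms and $1$. It exists because $4\bar q<\lambda$. We now set $M=\lceil6\log N/|\log\theta|\rceil$.

Suppose that a piece of a strand, lying in $1\le\tau\le\beta-1$, leads from a given site and integer time $y_1$ to a checkpoint at distance at least $d$. Let $J=\lfloor d/(4M)\rfloor$. For $j<J$, let $y_{j+1}$ be the checkpoint following the last one on the piece that is within distance $3M$ of $y_j$.

Consecutive checkpoints are within distance $1$. Hence consecutive $y_j$ are within distance $4M$, and each of $y_1,\dots,y_J$ is at least $4M$ from the final point. Their mutual distances exceed $3M$. The trails starting at these points therefore belong to the piece and are more than $3$ apart.

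Given $y_j$, the sum and integral over $y_{j+1}$, including its direction and a possible initial link, cost at most $CM^3$. For large $N$, the total weight of configurations containing such a piece is thus at most

$$e^{-\beta E_0}(CN^2M^3\theta^M)^J\le e^{-\beta E_0}\theta^{MJ/2}\le CN^3\theta^{d/8}e^{-\beta E_0}.\tag{13}$$

The spin gap follows. A non-singlet multiplet has a vector for which some charge $\sum_x\sigma_xn_{x\alpha}$ is nonzero. By the Perron–Frobenius theorem, a lowest vector $\Psi$ in that charge sector can be chosen nonnegative. Let $E$ be its energy. A strand with both ends at time $0$ joins opposite sublattices and contributes no charge. Every configuration of positive weight therefore has a strand from time $0$ to time $\beta$. For integer $\beta$, Eq. (13) gives

$$e^{-\beta E}\le CVN^3\theta^{(\beta-2)/8}e^{-\beta E_0}.$$

Letting $\beta\to\infty$ yields $E-E_0\ge|\log\theta|/8$.

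For the correlations, put $\Sigma_x=n_{x1}-n_{x2}$. Symmetry gives $G(x)=\frac12(N^2-1)\langle\Sigma_0\Sigma_x\rangle$. The ground space has an orthonormal basis of nonnegative vectors, obtained from the irreducible blocks of $H$. Take each of them as $\Psi$, choose an even $\beta>2|x|+4$, and insert $\Sigma_0\Sigma_x$ at time $\beta/2$.

If the strand through a slot at the origin stays at distance less than $|x|$, it is a closed loop avoiding $x$. Its contribution then vanishes on summing its color. Equation (13) bounds the rest by $Cn^2N^3\theta^{|x|/8}$. This completes the proof of (ii).

It remains to establish order above the threshold. The usual infrared argument adds the bounds for all $N^2-1$ spin components, and loses a factor of order $\sqrt N$ when $n\propto N$. We avoid this loss by bounding fluctuations in operator norm. The ingredients are Gaussian domination [8,10], Herbst's argument for exponential moments [18], and a net argument familiar from random matrices [19].

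Let $D=n+N$, and let $f\ne0$ be real with $\sum f_x=0$. With $\Delta$ the lattice Laplacian, set

$$X=\sum_xf_xn_{x1},\qquad\nu=\|f\|_2\,(f,(-\Delta)^{-1}f)^{1/2}.$$

Since $-\Delta\le8$, we have $\|f\|_2^2\le3\nu$.

In Eq. (2), replace $n_{x1}$ by $n_{x1}-\varphi_x$ in $C^{11}$, and take $h_x=(2/N)[(n_{x1}-\varphi_x)^2-n_{x1}^2]$. A constant $\varphi$ leaves $H$ unchanged. Therefore

$$H-\frac1N\sum_x(-\Delta\varphi)_x\,n_{x1}+\frac1{2N}(\varphi,-\Delta\varphi)\ge E_0 .$$

Optimizing over $\varphi\propto(-\Delta)^{-1}f$ shows that every state obeys

$$\langle X\rangle^2\le2N\,(f,(-\Delta)^{-1}f)\,\langle H-E_0\rangle .\tag{14}$$

Apply this to the normalized vector $e^{sX/2}\Omega$, where $\Omega$ is any ground state and $s$ is now a real parameter with $|s|\|f\|_\infty\le1$. The vector is annihilated by $e^{sX/2}(H-E_0)e^{-sX/2}$. Taking the Hermitian part of this operator gives

$$\langle H-E_0\rangle_s=\frac1N\sum_{b=(xy)}\Big[\cosh\frac{s(f_x+f_y)}2-1\Big]\langle U_b\rangle_s\le\frac{2s^2D^2\|f\|_2^2}N .$$

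Here $U_b$ is the part of $A_b^\dagger A_b$ that changes $n_{x1}$. Its entries are nonnegative and dominated by those of $A_b^\dagger A_b$, so $\|U_b\|\le D^2$. Equation (14) yields $|\langle X\rangle_s|\le2D\nu|s|$. Since $\langle X\rangle_s$ is the derivative of $\log\langle\Omega,e^{sX}\Omega\rangle$,

$$\langle e^{sX}\rangle\le e^{D\nu s^2}.\tag{15}$$

Now measure every spin in coherent states, using $z_x^{\otimes n}$ on even sites and $\bar z_x^{\otimes n}$ on odd sites, where $z_x\in\mathbb C^N$ is a unit vector. From here on, $\mathbb E$ denotes the average over the outcomes. The projections $P_x=z_xz_x^\dagger$ are classical random matrices whose joint law is invariant under simultaneous unitary conjugation. Integrating $P_x^{\alpha\beta}$ against the coherent-state projectors gives $(T_x^{\beta\alpha}+\delta_{\alpha\beta})/D$. Hence

$$\mathbb E\operatorname{tr}P_xP_y=\frac1N+\frac{G(x-y)}{D^2}\qquad(x\ne y).\tag{16}$$

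The operators representing functions of the $P_x^{11}$ are diagonal in the occupation basis. We can therefore generate these variables by first sampling the occupations and then drawing independent $\operatorname{Beta}(n_{x1}+1,D-n_{x1}-1)$ variables. A beta variable $B$ whose parameters sum to $D$ satisfies $\mathbb Ee^{u(B-\mathbb EB)}\le e^{u^2/(8(D+1))}$ for all real $u$ [20]. Together with Eq. (15) and unitary invariance, this gives

$$\mathbb E\,e^{sD\,w^\dagger Yw}\le e^{2D\nu s^2},\qquad Y=\sum_xf_xP_x,$$

for every unit vector $w$ and $|s|\|f\|_\infty\le1$.

The unit sphere of $\mathbb C^N$ has a $1/4$-net of at most $9^{2N}$ points, and $\|Y\|$ is at most twice the maximum of $|w^\dagger Yw|$ on this net [19]. Jensen's inequality gives $\mathbb E\|Y\|\le10N/(sD)+4\nu s$ for admissible $s>0$. The choice $s=(N/(3D\nu))^{1/2}$ is admissible, so

$$\mathbb E\Big\|\sum_xf_xP_x\Big\|\le20\sqrt{N\nu/D}.\tag{17}$$

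Let $\bar P_R$ be the average of $P_x$ over the square $[0,R)^2$. For $R<R'\le\min(2R,L)$, the function $f$ representing $\bar P_R-\bar P_{R'}$ has $\|f\|_2\le1/R$. The Neumann gap of the larger square is at least $4/R'^2$, so $(f,(-\Delta)^{-1}f)\le1$ and $\nu\le1/R$. Summing Eq. (17) over doubling scales gives $\mathbb E\|\bar P_R-\bar P_L\|\le70\sqrt{N/(DR)}$. Both matrices are positive with unit trace, and therefore

$$\big|\mathbb E\operatorname{tr}\bar P_R^2-\mathbb E\operatorname{tr}\bar P_L^2\big|\le140\sqrt{\frac N{DR}} .\tag{18}$$

This holds for all $n$, $N$ and $R\le L$. Equation (16) and the bound $0\le G(0)\le D^2$ also give

$$\mathbb E\operatorname{tr}\bar P_L^2=\frac1N+\Big(1-\frac1N\Big)\frac{n^2}{D^2}\,m_L^2+O(1/V),\tag{19}$$

with an absolute constant in the error term.

If (i) failed, it would fail by a fixed amount along a sequence with $n\to\infty$ and $n/N\to\kappa\in[0,\infty]$, in which $L$ may be taken to grow as fast as we wish. There are three cases.

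- If $\kappa<\kappa_c$, then (ii) gives $m_L\to0$ as $L\to\infty$ for every late member.
- If $\kappa_c\le\kappa<\infty$, Eqs. (6), (7) and (16) determine the limit of $\mathbb E\operatorname{tr}\bar P_R^2$ at fixed $R$. Since $\Gamma^*_{0x}\to\rho$ by the Riemann–Lebesgue lemma, this limit tends to $\rho^2/(1+\kappa)^2$ as $R\to\infty$. Equations (18) and (19) then give $m_L\to\rho/\kappa=1-\kappa_c/\kappa$.
- If $\kappa=\infty$, take $R=1$, for which $\operatorname{tr}\bar P_1^2=1$. The same two equations give $m_L\to1$, whether or not $N$ stays bounded.

Each case contradicts the assumed failure, so (i) is proved.

In conclusion, the Néel boundary, previously located numerically for $n\le4$, has the exact asymptotic slope $1/\kappa_c$. Outside a window of width $o(n)$ in $N$, the ground state either has Néel order with magnetization $1-\kappa_cN/n+o(1)$, or has a spin gap and exponentially decaying spin correlations. Any nonmagnetic phase with gapless spin excitations is therefore confined to that window at large $n$. The proof uses compactness and does not say how large $n$ must be. It also leaves open the singlet gap, and the VBS patterns depending on $n$ modulo $4$ that were predicted in [2].

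---

[1] D. P. Arovas and A. Auerbach, Phys. Rev. B **38**, 316 (1988).

[2] N. Read and S. Sachdev, Nucl. Phys. B **316**, 609 (1989); Phys. Rev. B **42**, 4568 (1990).

[3] G. Misguich, Phys. Rev. B **86**, 245132 (2012).

[4] K. Harada, N. Kawashima and M. Troyer, Phys. Rev. Lett. **90**, 117203 (2003).

[5] K. S. D. Beach, F. Alet, M. Mambrini and S. Capponi, Phys. Rev. B **80**, 184401 (2009).

[6] N. Kawashima and Y. Tanabe, Phys. Rev. Lett. **98**, 057202 (2007).

[7] T. Okubo, K. Harada, J. Lou and N. Kawashima, arXiv:1504.05332.

[8] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[9] E. J. Neves and J. F. Perez, Phys. Lett. A **114**, 331 (1986).

[10] T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

[11] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.

[12] J. E. Björnberg and K. Ryan, *Exponential decay in O(n)-invariant quantum spin systems*, preprint (2025).

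[13] A. J. Kupiainen, Commun. Math. Phys. **73**, 273 (1980).

[14] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[15] R. Simon, N. Mukunda and B. Dutta, Phys. Rev. A **49**, 1567 (1994).

[16] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[17] D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[18] M. Ledoux, *The Concentration of Measure Phenomenon* (American Mathematical Society, 2001).

[19] R. Vershynin, *High-Dimensional Probability* (Cambridge University Press, 2018), Chap. 4.

[20] O. Marchal and J. Arbel, Electron. Commun. Probab. **22**, no. 54 (2017).
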